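\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BN}{\mathbb N}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\bExt}{\mathbf{Ext}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{rem*}{Remark}

\begin{document}

\title{Simple amenable groups of type $FP_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{amenable groups; finiteness properties; homology stability; Houghton groups.}

\begin{abstract}
We construct infinite simple amenable groups of type $FP_\infty$. In particular, the structure theorem for elementary amenable groups of type $FP_\infty$ does not extend to amenable groups. Our groups are amenable because they are approximated by multidimensional Houghton groups, and their finiteness properties come from a homological stability argument.
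\end{abstract}

\maketitle

\section*{Introduction}

Houghton's group $\mathcal H_n$ \cite{H} consists of the permutations of $\BN\times[n]$ that are eventually a translation on each copy of $\BN$, where $[n]=\{1,\dots,n\}$. It is amenable and contains every finite group. By a theorem of Brown \cite{Br2}, it has type $FP_m$ exactly when $m<n$. Here a group has type $FP_m$ if the trivial module $\BZ$ has a projective resolution that is finitely generated up to degree $m$, and type $FP_\infty$ if this holds for all $m$.

More generally, let $\tilde{\mathcal H}_{k,n}$ be the group of permutations of $\BN^k\times[n]$ that are translations on the parts of a finite partition into products of intervals. Bieri and Sach \cite{BS} extended Brown's theorem to these groups. Patzt and Wu \cite{PW} showed that their homology stabilises as $n$ grows, and used the finiteness properties to prove representation stability for the untwisted groups. In each fixed degree, these amenable groups are thus well behaved once $n$ is large.

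None of the groups $\tilde{\mathcal H}_{k,n}$ with $k\ge1$ is of type $FP_\infty$, and there is a general reason for this. They are elementary amenable, and an elementary amenable group of type $FP_\infty$ is virtually solvable and virtually torsion-free. This rests on a theorem of Kropholler \cite{K}; see \cite{KMN}. It is natural to ask whether amenability alone forces the same conclusion. We show that it does not.

\begin{thmA}
There is an infinite simple amenable group of type $FP_\infty$.
\end{thmA}

\begin{rem*}
Grigorchuk \cite{G2} found a finitely presented amenable group that is not elementary amenable. Finitely generated infinite simple amenable groups were found by Juschenko and Monod \cite{JM}, building on Matui \cite{M1}, and a finitely presented one was recently constructed in \cite{O}. To our knowledge, no infinite simple amenable group of type $FP_3$ was known, and no amenable group of type $FP_\infty$ that is not virtually solvable.
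\end{rem*}

The construction depends on a sequence of parameters, and gives the following more precise result.

\begin{thmB}
There are $2^{\aleph_0}$ pairwise non-isomorphic simple amenable groups of type $FP_\infty$ that are acyclic over $\BZ$, contain every finite group, and are not finitely presented.
\end{thmB}

\begin{rem*}
Non-amenable groups of type $FP_\infty$ that are not finitely presented go back to Bestvina and Brady \cite{BB}. Leary \cite{Le} found uncountably many, and Llosa Isenrich, Schesler, and Wu \cite{LSW} found simple ones. We do not know whether Theorem A holds with $F_\infty$ in place of $FP_\infty$.
\end{rem*}

Our groups permute the cells of a complex $Y_2$ by local rules. This complex is the first of a sequence $Y_2,Y_3,\dots$, in which $Y_j$ consists of large polytopes whose labels encode $Y_{j+1}$. The dimension of the polytopes grows with $j$, and this gives the finiteness properties. The code is written on walls that are very far apart. Over a long range of scales the group therefore looks like a multidimensional Houghton group, and this gives amenability.

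Several ideas are borrowed. Amenability by fast approximation appears in \cite{G1,OOS}, and hierarchies in which each level simulates the next appear in \cite{DRS}. Lemma \ref{lem:border} is a version of ``forcing the border'' from tiling theory (cf.\ \cite{AP}). Complexes of disjoint embeddings are the standard tool for homological stability in this setting \cite{PW,SW,Li}, and Lemma \ref{lem:chess} is a weighted form of the connectivity of chessboard complexes \cite{BLVZ}.

We define the groups in Section \ref{sec:groups} and show that they are acyclic in Section \ref{sec:hom}, using a theorem of Li. Section \ref{sec:amen} treats simplicity and amenability. In Section \ref{sec:fin} we prove that the groups are of type $FP_\infty$ and deduce Theorems A and B.

\section{The groups}\label{sec:groups}

All cell complexes are regular CW complexes. We write $e'\le e$ if $e'$ is a face of $e$, possibly $e$ itself, and then call $e$ a \emph{coface} of $e'$. Distances between cells are measured in the graph that joins every cell to its proper faces.

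\begin{defn}
Let $T$ be a finite complex. A \emph{labelled complex} over $T$ is a complex $Y$ with a map $\kappa\colon Y\to T$ that takes each closed cell isomorphically onto a closed cell, and a function $\theta$ from the cells of $Y$ to a finite set. We call $\kappa(e)$ the \emph{colour} and $\theta(e)$ the \emph{type} of $e$, and we require the following.
\begin{itemize}
\item[\textbf{L1}] Distinct cofaces of a cell have distinct colours.
\item[\textbf{L2}] The type of a cell determines its colour and the set of types of its cofaces.
\end{itemize}
\end{defn}

By L1, every pair $t'<t$ in $T$ defines an involution on the cells of $Y$, which exchanges each cell of colour $t$ with its face of colour $t'$. A \emph{word} means a word in these involutions.

\begin{defn}
The \emph{$r$-pattern} of a cell $e$ is the function $w\mapsto\theta(we)$ on words of length at most $r$. A set of cells, or a function on cells, is \emph{local of radius $r$} if it depends only on $r$-patterns. A map $g$ from such a set to the cells of $Y$ is \emph{local of radius $r$} if $g(e)=we$, where $w$ has length at most $r$ and depends only on the $r$-pattern of $e$.
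\end{defn}

Local sets form a Boolean algebra. Composites of local maps and inverses of local injections are local.

We now fix some data for each $j\ge2$. Let $d_j=2j(j+1)$. Let $T_j$ be the finite complex with one cell for each combinatorial isomorphism class of convex polytopes whose vertices carry distinct labels from $(\BZ/3)^{d_j}\times 2^{[j]}$. Choose a triangulation $S_j$ of $T_j$ that refines the barycentric subdivision and has the following two properties. The \emph{carrier} of a simplex is the smallest cell containing it.
\begin{itemize}
\item[\textbf{S1}] For every vertex $v$ of $S_j$ there is a vertex $\phi(v)$ of $T_j$ that lies in the carrier of every simplex at distance at most $4j+1$ from $v$.
\item[\textbf{S2}] The number of vertices of $S_j$ in each open cell of $T_j$ of positive dimension is divisible by $j!$.
\end{itemize}
Property S1 holds as soon as the mesh is small compared with a Lebesgue number of the cover of $T_j$ by open vertex stars. We can then arrange S2 by stellar subdivisions.

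For a simplex $s$ of $S_j$, let $\Phi(s)$ be the smallest face of its carrier that contains $\phi(v)$ for all vertices $v$ of $s$. Then $\Phi$ preserves the face relation. By the acyclic carrier lemma, $\phi$ extends to a chain map $\phi\colon C_*(S_j)\to C_*(T_j)$ with $\phi(s)$ supported in the closed cell $\Phi(s)$.

If $Y$ is a labelled complex over $T_j$, then $S_j$ pulls back to a triangulation $Z$ of $Y$. We give a simplex of colour $s$ with carrier $e$ the type $(s,\theta(e))$. This makes $Z$ a labelled complex over $S_j$. The maps $\Phi$ and $\phi$ lift to $Z$.

\begin{lem}\label{lem:subdiv}
Let $f,f'$ be simplices of $Z$ at distance at most $4j$. Then $\Phi(f)$ is a face of the carrier of $f'$. If $f$ and $f'$ have the same colour, then $f=f'$.
\end{lem}

\begin{proof}
Follow a shortest path from $f$ to $f'$. Consecutive carriers are comparable. By S1, none of the vertices $\phi(v)$ with $v\le f$ is lost when we pass to a smaller carrier. Hence all the carriers contain $\Phi(f)$. The second statement now follows from L1.
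\end{proof}

In particular, a connected subcomplex of $Z$ whose vertices use $m\le2j$ colours has at most $m$ vertices. Otherwise it would contain $m+1$ vertices at mutual distance at most $2m$.

Next we turn a labelled complex $Y_{j+1}$ over $T_{j+1}$, with triangulation $Z_{j+1}$, into a labelled complex $Y_j$ over $T_j$. The types of $Y_j$ will lie in the finite set $\Theta_j$ of all possible values of the data T1--T3 below. This set depends only on $j$. We assume that the types of $Y_{j+1}$ lie in $\Theta_{j+1}$.

A \emph{symbol} is either a vertex of $S_{j+1}$ or a pair consisting of a simplex of $S_{j+1}$ and an element of $\Theta_{j+1}$. So the vertex colours and the types of $Z_{j+1}$ are symbols. Fix a list in which every symbol appears exactly $j!$ times, and let $q_j$ be its length.

The only parameter of the construction is an integer $\ell_j\ge100j^2$ divisible by $6(j!)^2$. We call $\ell_j,2\ell_j,\dots,q_j\ell_j$ the \emph{marks}, and write the symbols of our list on them in order. Put
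\[
L_j=(q_j+1)\ell_j-1,\qquad
\Delta_j=\Big\{(a_0,\dots,a_j)\in\BR_{\ge0}^{j+1}\ \Big|\ \sum a_i=L_j\Big\},\qquad
Q_j=(\Delta_j)^{2j}\subset\BR^{d_j}.
\]
We cut $Q_j$ into cells along all hyperplanes on which a coordinate is an integer. Let $h_i$ be the coordinate $a_0$ of the $i$-th factor. We call $h_1,\dots,h_{2j}$ the \emph{heads}. The first $j$ heads are \emph{readers} and the others are \emph{testers}. For a closed cell $\xi$ of $Q_j$, the set $h_i(\xi)$ is an integer or a unit interval. Fix a vertex $o_j$ of $Q_j$ at which all heads vanish.

We say that $\xi$ \emph{reads} a vertex $v$ of $S_{j+1}$ if $h_i(\xi)$ is a mark with symbol $v$ for some reader $h_i$. Let $\tilde T_j\subset Q_j\times S_{j+1}$ be the subcomplex of all cells $\xi\times s$ such that $s$ is a vertex or $\xi$ reads all vertices of $s$. Define
\[
Y_j=\{\xi\times f\subset Q_j\times Z_{j+1}\mid \xi\times\kappa(f)\in\tilde T_j\}.
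\]
For a vertex $z$ of $Z_{j+1}$, put
\[
I(\xi,z)=\{i\le j\mid h_i(\xi)\subset[m-1,m+1]\text{ for a mark $m$ with symbol }\kappa(z)\}.
\]
We label a vertex $x\times z$ of $Y_j$ by $x$ modulo $3$ and by the set of readers that read $\kappa(z)$ at $x$. The colour of a cell is given by the labels of its vertices.

Given a cell $\xi\times f$, let $\mathcal E$ be the set of all $f'\ge f$ with $\xi\times f'\in Y_j$. The \emph{name} of $f'\in\mathcal E$ is the set of all $I(\xi,z)$, where $z$ is a vertex of $f'$. The type of $\xi\times f$ consists of the following data.
\begin{itemize}
\item[\textbf{T1}] The cell $\xi$ up to translation by $3\BZ^{d_j}$, and the set of coordinates that vanish identically on $\xi$.
\item[\textbf{T2}] The set of names of the members of $\mathcal E$.
\item[\textbf{T3}] For each tester $h_i$, the name of the simplex $f'\in\mathcal E$, if there is one, such that $h_i(\xi)$ is a mark with symbol $\theta(f')$.
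\end{itemize}

\begin{lem}\label{lem:labelled}
$Y_j$ is a labelled complex over $T_j$. If $\xi\times f_1$ and $(\xi+v)\times f_2$ have the same type, then translating by $v$ and matching names gives a type-preserving bijection between their cofaces.
\end{lem}

\begin{proof}
Suppose that $x'\times z'$ and $x''\times z''$ have the same label and both lie in cofaces of a vertex $x\times z$. Then $x'=x''$, because they are congruent modulo $3$ and differ by at most $2$ in each coordinate. If $z'\ne z''$, we may assume that $z'\neq z$. Then $\kappa(z')$ is read at $x'$. The same reader reads $\kappa(z'')$, so $\kappa(z')=\kappa(z'')$, which contradicts Lemma \ref{lem:subdiv}. Hence colours are well defined and L1 holds.

If $\mathcal E$ contains a simplex of positive dimension, then all vertices of members of $\mathcal E$ are read and have distinct colours. Their sets $I(\xi,z)$ are then non-empty and disjoint. So in every case T2 determines the poset $\mathcal E$, whose least element is $f$.

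For a vertex $x$ of $\xi$, the readers of $\kappa(z)$ at $x$ are the $i\in I(\xi,z)$ with $h_i(x)\equiv0$ modulo $3$. Thus the type determines the colour.

The data T1 determine the cofaces $\xi'$ of $\xi$ up to translation, together with their own data T1. The set $I(\xi',z)$ consists of the $i\in I(\xi,z)$ for which $h_i(\xi')$ is not congruent to $[1,2]$ modulo $3$. Moreover $\xi'$ reads $\kappa(z)$ if and only if $h_i(\xi')$ is a multiple of $3$ for some such $i$. Finally, a tester lies on a mark on $\xi'$ if and only if it does so on $\xi$ and is constant on $\xi'$. So the type of $\xi\times f$ determines which $\xi'\times f'$ are cofaces and what their types are.
\end{proof}

We now iterate this construction for a sequence $\ell_2,\ell_3,\dots$. Let $Y_n^{(n)}$ be a single vertex with label $(o_n\bmod 3,\emptyset)$ and any type, and construct $Y_{n-1}^{(n)},\dots,Y_2^{(n)}$ from it. Identifying this vertex with $o_n\in Q_n=Y_n^{(n+1)}$ gives colour-preserving inclusions $Y_j^{(n)}\subset Y_j^{(n+1)}$.

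The cofaces of $o_n$ are far from all marks, so their types in $Y_n^{(n')}$ do not depend on $n'>n$. The same then holds for all cells of $Y_j^{(n')}$ that lie over them. Hence $Y_j=\bigcup_nY_j^{(n)}$ is a labelled complex, and $Y_j$ arises from $Y_{j+1}$ by our construction for every $j\ge2$.

Let $E_j$ be the set of cells of $Y_j$. A cell $\xi\times f$ can be written as a pair $(u,e)$, where $u=\xi\times\kappa(f)\in\tilde T_j$ and $e$ is the carrier of $f$. The projection $\pi\colon E_j\to E_{j+1}$, $(u,e)\mapsto e$, preserves the face relation.

\begin{lem}\label{lem:levels}
\begin{enumerate}
\item[(a)] The cell $\xi$ and the $r$-pattern of $f$ determine the $r$-pattern of $\xi\times f$. For every word $w$ of length at most $r$, they also determine $\xi'$ and a word $w'$ of length at most $r$ with $w(\xi\times f)=\xi'\times w'f$. The same holds for $u$ and $e$ in place of $\xi$ and $f$.
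\item[(b)] If $g$ is a local map on $E_{j+1}$ and $u,u'\in\tilde T_j$, then $(u,e)\mapsto(u',g(e))$, defined where both sides are cells, is a local map on $E_j$.
\end{enumerate}
\end{lem}

\begin{proof}
By L2, the cell $\xi$ and the type of $f$ determine the type of $\xi\times f$ and the list of its neighbours. Likewise $\kappa(f)$ and $\theta(e)$ determine the type and the neighbours of $f$. Part (a) follows by induction on $r$.

For (b), we first show that $u$ and $\theta(e)$ are local functions of $(u,e)=\xi\times f$. The colour of a neighbour shows how $\xi$ changes and whether $f$ changes. We can thus pass to a vertex $z$ of $f$ and explore $Q_j\times z$ while recording our displacement. Since T1 shows where the coordinates vanish, this determines $\xi$. Next we keep $f$ fixed and move one tester over all marks. By T3, the name of $f$ is reported exactly at the marks with symbol $\theta(f)=(\kappa(f),\theta(e))$. This determines $u$ and $\theta(e)$.

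The part of $\tilde T_j$ over a closed cell $t$ of $T_{j+1}$ is connected, because two readers can read any edge. A path in it from $u$ to $u'$ defines a word. For every $e$ of colour $t$, this word takes $(u,e)$ to $(u',e')$, where $e'$ is the corresponding face of $e$. So the generating involutions of $E_{j+1}$ lift to local maps, and (b) follows.
\end{proof}

Choose a vertex of $S_{j+1}$ in each open cell of $T_{j+1}$, and let $\hat e$ be the corresponding vertex in $e\in E_{j+1}$. We regard $E_{j+1}$ as a subset of $E_j$ by $e\mapsto o_j\times\hat e$. This gives
\[
\Omega:=E_2\supset E_3\supset\cdots.
\]
By Lemma \ref{lem:levels}, each $E_j$ is local in $\Omega$, and ``local'' has the same meaning at every level.

\begin{defn}
For a non-empty local set $U\subset\Omega$, let $G_U$ be the group of local bijections of $U$. We regard it as a subgroup of $G_\Omega$.
\end{defn}

For every $j$, a point of $\Omega$ can be written as $(u,\xi\times f)$, where $\xi\times f\in E_j$ and $u$ lies in the finite set $\tilde T_{<j}$ of cells of $\tilde T_2\times\dots\times\tilde T_{j-1}$. By Lemma \ref{lem:levels}(a), a local set or map of radius $r$ on $\Omega$ is described by $u$ and the $r$-pattern of $\xi\times f$, with the same $r$ for all $j$.

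A \emph{$j$-tile} is a fibre of the projection $\Omega\to E_{j+1}$. A point is \emph{$j$-generic} if all $h_i(\xi)$ have distance more than $2j$ from the marks. In that case $f$ is a vertex, and the $j$-pattern of $\xi\times f$ depends only on $\xi$. We choose the $\ell_j$ one after another, so large that the following holds.
\begin{itemize}
\item[\textbf{R1}] In every $j$-tile, the proportion of points that are not $j$-generic is at most $1/j$.
\end{itemize}
This is possible. The proportion of cells of $Q_j$ near a mark tends to $0$ as $\ell_j\to\infty$, and a $j$-tile has between $1$ and $|\tilde T_{<j}|\,|S_{j+1}|$ points over each cell of $Q_j$, where $|S_{j+1}|$ counts simplices. We will impose one more lower bound R2 on $\ell_j$ in Section \ref{sec:amen}. It also depends only on $j$ and $\ell_2,\dots,\ell_{j-1}$.

\begin{lem}\label{lem:measure}
\begin{enumerate}
\item[(a)] For every word there is a finite partition of $\Omega$ into local sets such that the word fixes each point that it maps into its own part. In particular, the set on which two local maps agree is local.
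\item[(b)] Finitely many translates of any non-empty local set cover $\Omega$.
\item[(c)] There is a finitely additive probability measure $\mu$ on local sets, invariant under local injections, such that $\mu(U)<\mu(V)$ implies that there is a local injection $U\to V$.
\item[(d)] We have $\mu(E_j)\to0$, and $\Omega$ has finite partitions into local sets of arbitrarily small measure.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let the word have length at most $j$, and partition $\Omega$ according to $(u,\xi,\kappa(f))$. The word moves $f$ by at most $j$, so Lemma \ref{lem:subdiv} applies.

(b) A given point of a local set $U$ has the form $(u,o_j\times z)$ for all large $j$. It is then $j$-generic. So for large $j$ the set $U$ contains $(u,o_j\times z')$ for every vertex $z'$. Now use Lemma \ref{lem:levels}(b).

(c) If $U$ has radius at most $j$, its density among the generic points is the same in all $j$-tiles. Tiles of higher level are unions of $j$-tiles. So by R1 the densities of $U$ in the tiles converge uniformly to a number $\mu(U)$. A word of length at most $j$ keeps $j$-generic points in their tiles, so $\mu$ is invariant.

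If $\mu(U)<\mu(V)$ and $j$ is large, every $j$-tile contains fewer points of $U$ than of $V$. The positions of these points in the tile over $e$ are local functions of $e$. We choose an injection for each of the finitely many cases.

(d) The set $E_{j+1}$ and the parts used in (a) meet every $j$-tile in at most one point.
\end{proof}

The Stone space of the algebra of local sets is therefore a Cantor set. The generating involutions act on it as on a subshift, and $\Omega$ is a dense orbit. Let $\mathcal G$ be the groupoid of germs of this action. By Lemma \ref{lem:measure} it is principal, Hausdorff and minimal, and it has comparison in the sense of \cite[2.1]{Li}. Its compact open bisections are the local injections. Thus $G_U$ is the topological full group of the restriction of $\mathcal G$ to $U$.

We need one more observation. For a set $A$ of marks, let $Y_j^A$ be the labelled complex built from $Y_{j+1}$ after erasing all marks outside $A$.

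\begin{lem}\label{lem:erase}
Every ball of radius $j$ in $Y_j^A$ is isomorphic, with its types, to a ball of radius $j$ in $Y_j$.
\end{lem}

\begin{proof}
Consider the factors of the centre whose head is within $3j$ of an erased mark. In each of them, lower the head by $\ell_j/2$ and raise the largest other coordinate by $\ell_j/2$. This is a translation by an element of $3\BZ^{d_j}$. The altered coordinates stay away from $0$ throughout both balls, and the altered heads see no mark in either ball.
\end{proof}

\section{Homology}\label{sec:hom}

In this section we attach several chain complexes to the sequence $(Y_j)$ and use them to show that the groups $G_U$ are acyclic.

Fix a non-empty local set $W$. We use five functors on non-empty local sets $V$, all contravariant for local injections:
\begin{itemize}
\item $P(V)$, the free abelian group on the local injections $V\to W$;
\item the constant functor $\BZ$, and the kernel $\bar P(V)$ of the augmentation $P(V)\to\BZ$;
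\item $\Lambda(V)$, the group of functions $V\times W\to\BZ$ spanned by the graphs of local injections from local subsets of $V$ to $W$;
\item $C(V)$, the group of local functions $V\to\BZ$.
\end{itemize}
The group $G_W$ acts on $P$, $\bar P$ and $\Lambda$ by postcomposition.

Let $F$ be one of these functors. For a type $\theta$ that occurs in $Y_j$, let $E_\theta$ be the set of cells of that type. If one cell of type $\theta'$ has a coface of type $\theta$, then each has exactly one. This gives a local injection $E_{\theta'}\to E_\theta$. These injections make
\[
F_j(t)=\bigoplus_{\theta\text{ of colour }t}F(E_\theta)
\]
a coefficient system on $T_j$, with maps from each cell to its faces. Let $K_j(F)=C_*(T_j;F_j)$ be its cellular chain complex.

We pull $F_{j+1}$ back to $S_{j+1}$ by taking carriers, and from there to $\tilde T_j$. Call $(\xi,\theta(f))$ the \emph{fine type} of $\xi\times f$. It determines the type. The summands of $C_*(\tilde T_j;F_{j+1})$ are the values of $F$ on the sets of cells of a given fine type. We obtain chain maps
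\[
\psi_j\colon K_j(F)\xrightarrow{\ \alpha\ }C_*(\tilde T_j;F_{j+1})\xrightarrow{\ \beta\ }C_*(S_{j+1};F_{j+1})\xrightarrow{\ \phi\ }K_{j+1}(F),
\]
where $\alpha$ is restriction and $\beta$ is induced by the projection. Let $K_\infty(F)$ be the direct limit.

Concretely, $K_j(C)$ consists of the possibly infinite cellular chains on $Y_j$ whose coefficients form a local function. An element of $K_j(\Lambda)$ is a family $(z_y)_{y\in W}$ of finite chains that depend locally on $y$ and lie at bounded distance from the projection of $y$ to $E_j$. In both cases $\psi_j$ takes a cell $e$ to a chain in the closed cell $\pi(e)$. Summing the coefficients of $z_y$ gives an augmentation $K_j(\Lambda)\to C(W)$.

\begin{lem}\label{lem:border}
The natural maps $K_\infty(P)\to K_\infty(\Lambda)$ and $K_\infty(\BZ)\to K_\infty(C)$ are isomorphisms.
\end{lem}

\begin{proof}
The group $C(V)$ is the direct limit of the groups $\bigoplus_a\BZ$ over the finite local partitions $V=\bigsqcup_a V_a$. By Lemma \ref{lem:measure}(a), the group $\Lambda(V)$ is the corresponding limit of the groups $\bigoplus_aP(V_a)$.

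The composite $\psi_n\cdots\psi_j$ is an integer combination, independent of $F$, of maps induced by local injections $E_{\theta'}\to E_\theta$. It suffices to show that, for a given finite local partition of $E_j$ and large $n$, each of these injections has its image in a single part. Indeed, the composite then factors through the direct sum belonging to this partition, which gives both injectivity and surjectivity in the limit.

The injections have the form $e\mapsto(u,\xi\times f)$, where $u$, $\xi$ and $\kappa(f)$ are fixed, $f$ lies in $Z_{n+1}$, and $e\le\Phi(f)$. Let the partition have radius $r\le n$. By Lemma \ref{lem:subdiv}, every simplex within distance $r$ of $f$ is carried by a coface of $e$. So $\theta'$ determines the $r$-pattern of $f$, and hence the part containing $(u,\xi\times f)$.
\end{proof}

\begin{lem}\label{lem:resolution}
$K_\infty(\Lambda)$ is a resolution of $C(W)$.
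\end{lem}

\begin{proof}
The augmentation is clearly surjective. Let $(z_y)$ be a cycle of the augmented complex at level $j$, with $z_y$ within distance $r$ of the projection of $y$. At every later level, its image lies within distance $r+1$ of the projection of $y$.

By Lemma \ref{lem:subdiv}, at a sufficiently high level the image of $z_y$ therefore lies in the closed cell to which $y$ projects. We fill it there, using one chain contraction for each colour. The fillings depend locally on $y$.
\end{proof}

\begin{lem}\label{lem:homology}
The group $H_i(K_\infty(\BZ))$ vanishes for $i>0$ and is a $\BQ$-vector space for $i=0$.
\end{lem}

\begin{proof}
Let $R$ be $\BZ$ or $\BZ/p$, and let $z\in K_j(\BZ)\otimes R$ be a cycle of positive degree. It assigns a coefficient to each type. By Lemma \ref{lem:erase}, the same assignment defines a cycle on every $Y_j^A$. Let $z_A$ be its projection to $Z_{j+1}$.

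The contribution of a vertex $x$ of $Q_j$ to $z_A$ depends only on which of the at most $2j$ marks near its heads belong to $A$. So in the inclusion--exclusion formula
\[
\beta\alpha(z)=\sum_J\ \sum_{A\subset J}(-1)^{|J-A|}z_A,
\]
where $J$ runs through all sets of marks, the inner sum vanishes for $|J|>2j$.

Let $|A|\le2j$. The cycle $z_A$ lies in the subcomplex of $Z_{j+1}$ spanned by the vertices whose colours are written on $A$. Each component of this subcomplex has at most $2j$ vertices, all of different colours. Choose a vertex in each component, using a fixed order on the colours. By Lemma \ref{lem:subdiv}, the map $\phi$ takes the whole component into the closed carrier of that vertex. Filling there, we see that $\phi(z_A)$ bounds in $K_{j+1}(C)\otimes R$.

By Lemma \ref{lem:border}, we get $H_i(K_\infty(\BZ)\otimes R)=0$ for $i>0$. The case $R=\BZ/p$ shows that $H_0(K_\infty(\BZ))$ is torsion-free.

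It remains to show that the class of a $0$-chain $z\in K_j(\BZ)$ is divisible by $j!$, since $j$ can be taken arbitrarily large. The coefficient of a vertex $y$ in $\beta\alpha(z)$ is $\sum_x z(x\times y)$. Fix all factors of $x$ except one, and let the remaining factor be $(m+\epsilon,a_1,\dots,a_j)$, with $m$ a mark and $\epsilon\in\{0,\pm1\}$. Then the type of $x\times y$ depends only on $\epsilon$, the symbol of $m$, the residues of the $a_i$ modulo $3$, and which $a_i$ vanish.

Prescribe $\epsilon$ and these data for the $a_i$, and suppose that $b$ of the $a_i$ are non-zero. The number of solutions is either zero for all $m$, or equal to $\binom{c-m/3}{b-1}$ with $c$ independent of $m$. Since $(j!)^2$ divides $m/3$, this number modulo $j!$ does not depend on $m$. Every symbol occurs $j!$ times, so these terms add up to a multiple of $j!$.

We discard such terms for one head after another. What remains is the sum over those $x$ that see no mark, and this is independent of $y$. Hence $\beta\alpha(z)$ is congruent modulo $j!$ to a multiple of the sum of all vertices of $Z_{j+1}$. By S2, the image of this sum under $\phi$ is homologous modulo $j!$ to the sum of all vertices of $Y_{j+1}$. The next map $\beta\alpha$ makes the latter divisible by the number of vertices of $Q_{j+1}$. This number is a power of $\binom{L_{j+1}+j+1}{j+1}$, which is divisible by $(j+1)!$ because $((j+1)!)^2$ divides $L_{j+1}+1$.
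\end{proof}

We quote the following result of Li.

\begin{thm}[{\cite[Theorems A, B, F]{Li}}]\label{thm:Li}
Let $\mathcal G$ be a minimal ample groupoid with comparison whose unit space is a Cantor set. There is a connective spectrum $\mathbb K$ with $H_*(\mathbb K)\cong H_*(\mathcal G)$ such that the topological full group of the restriction of $\mathcal G$ to any non-empty clopen set has the homology of $\Omega^\infty_0\mathbb K$.
\end{thm}

\begin{cor}\label{cor:acyclic}
Every $G_U$ is acyclic.
\end{cor}

\begin{proof}
Groupoid homology is $\mathrm{Tor}_*^{\BZ\mathcal G}(C(\Omega),C(\Omega))$, where $\BZ\mathcal G$ is the ring of compactly supported locally constant functions on $\mathcal G$ (cf.\ \cite[Section 2]{Li}). Take $W=\Omega$. Then $\Lambda(V)=\BZ\mathcal G\cdot1_V$ is projective and $C(\Omega)\otimes_{\BZ\mathcal G}\Lambda(V)=C(V)$. So $K_\infty(\Lambda)$ is a flat resolution by Lemma \ref{lem:resolution}, and $H_*(\mathcal G)=H_*(K_\infty(C))$.

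By Lemmas \ref{lem:border} and \ref{lem:homology}, the spectrum $\mathbb K$ is the Moore spectrum of a rational vector space. It is thus an Eilenberg--MacLane spectrum, and $\Omega_0^\infty\mathbb K$ is contractible.
\end{proof}

\section{Simplicity and amenability}\label{sec:amen}

We start with generation. A \emph{swap} is an involution that exchanges two disjoint local sets by a local bijection and fixes everything else.

\begin{lem}\label{lem:gen}
\begin{enumerate}
\item[(a)] If $3\mu(V)<\mu(W)$, then $G_W$ acts transitively on the local injections $V\to W$.
\item[(b)] Let $W=B\sqcup V_1\sqcup\dots\sqcup V_k$ with $3\mu(V_i)<\mu(B)$, and let $\tau_i$ swap $V_i$ with a subset of $B$. Then $G_W$ is generated by $G_B$ and $\tau_1,\dots,\tau_k$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Given two injections, choose a third whose image is disjoint from both, and use two swaps.

(b) By induction we may assume $k=1$. Since $G_B$ is the stabiliser of the inclusion $V_1\to W$, it suffices to move any local injection $V_1\to W$ to the inclusion. Use $G_B$ to move its image off $\tau_1V_1$, and apply $\tau_1$. The image now lies in $B$. By (a), an element of $G_B$ turns the injection into $\tau_1|_{V_1}$. Apply $\tau_1$ again.
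\end{proof}

\begin{prop}\label{prop:simple}
Every $G_W$ is simple and finitely generated, and contains every finite group.
\end{prop}

\begin{proof}
Let $g\ne1$ lie in a normal subgroup $N$. By Lemma \ref{lem:measure}(a) there is a non-empty local set $B$ with $gB\cap B=\emptyset$. The usual double commutator argument gives $[G_B,G_B]\subset N$, so $G_B\subset N$ by Corollary \ref{cor:acyclic}. Partition $W-B$ into sets $V_i$ with $6\mu(V_i)<\mu(B)$. The swaps $\tau_i$ are conjugate into $G_B$ by Lemma \ref{lem:gen}(a), so $N=G_W$ by Lemma \ref{lem:gen}(b).

Nekrashevych proved that the alternating full group of an expansive groupoid with infinite orbits is finitely generated \cite[5.6]{N}. This is a non-trivial normal subgroup of the full group. The restriction of $\mathcal G$ to $E_j$ is expansive, being the groupoid of germs of a finitely generated group acting on a subshift. Hence $G_{E_j}$ is finitely generated. For large $j$ the set $W$ contains a copy of $E_j$, so $G_W$ is finitely generated by Lemma \ref{lem:gen}(b).

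Finally, $W$ contains any prescribed number of disjoint copies of a sufficiently small local set, and $G_W$ permutes these copies arbitrarily.
\end{proof}

Let $\mathrm{Pet}(k,n)$ be the group of permutations of $\BZ^k\times[n]$ that are translations on the parts of a finite partition into products of intervals. Identifying each orthant with $\BN^k$ embeds it in $\tilde{\mathcal H}_{k,2^kn}$. The next lemma is known (cf.\ \cite{BS}).

\begin{lem}\label{lem:pet}
The groups $\tilde{\mathcal H}_{k,n}$, and hence the groups $\mathrm{Pet}(k,n)$, are amenable.
\end{lem}

\begin{proof}
An $r$-ray is a product of $r$ half-lines and $k-r$ points. Two $r$-rays have the same germ if their intersection is an $r$-ray. Let $H_r$ be the subgroup of elements supported on finitely many rays of dimension at most $r$. It acts on the germs of $r$-rays by finitary permutations. The kernel acts on each germ by a translation, which gives a homomorphism to an abelian group with kernel $H_{r-1}$. Since $H_{-1}$ is trivial, the lemma follows by induction.
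\end{proof}

We can now state the second condition on $\ell_j$. Put
\[
k=2(4j+1)d_j,\qquad n=2^j\,|\Theta_j|\,|\tilde T_{<j}|.
\]
A \emph{rule} is a self-map $\rho$ of $\BZ^k\times[n]$ that translates each orthant of each copy of $\BZ^k$ into some copy, by a vector with entries in $[-j,j]$. Here an orthant prescribes for every coordinate whether it is negative. Let $\hat\rho$ agree with $\rho$ on the fixed set of $\rho^2$ and be the identity elsewhere. Then $\hat\rho\in\mathrm{Pet}(k,n)$ and $\hat\rho^2=1$.

Let $\mathcal R_j$ be the set of elements of the free group $\mathbb F_j$ of rank $j$ that are trivial on $(\hat\rho_1,\dots,\hat\rho_j)$ for all rules $\rho_1,\dots,\rho_j$. There are finitely many rules, so $\mathbb F_j/\mathcal R_j$ is amenable by Lemma \ref{lem:pet}. Choose a finite set $D_j\subset\mathbb F_j$ that maps bijectively to a $1/j$-F\o lner set for the generators. Let $r_j$ bound the lengths of all words $\delta'^{-1}s\delta$, where $\delta,\delta'\in D_j$ and $s$ is a generator. These choices depend only on $j$ and $\ell_2,\dots,\ell_{j-1}$. We require:
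\begin{itemize}
\item[\textbf{R2}] $\ell_j>3j(r_j+2)$.
\end{itemize}

\begin{lem}\label{lem:model}
Let $g_1,\dots,g_j\in G_\Omega$ have radius at most $j$ and satisfy $g_i^2=1$. Then every $w\in\mathcal R_j$ of length at most $r_j$ is trivial on $(g_1,\dots,g_j)$.
\end{lem}

\begin{proof}
Fix $y_0\in\Omega$, and let $\mathcal O_r$ be the set of its images under products of at most $r$ of the $g_i$. Consider the ball of radius $j(r_j+2)$ in $Y_j$ around the projection of $y_0$. It contains the balls of radius $j$ around the projections of all points of $\mathcal O_{r_j+1}$.

By R2, each head comes within distance $1$ of at most one mark in this ball. So the simplices $f$ that occur in the ball span a connected subcomplex of $Z_{j+1}$ that is a single vertex or uses at most $j$ vertex colours. It has at most $j$ vertices and fewer than $2^j$ simplices.

We encode a point $(u,\xi\times f)\in\mathcal O_{r_j+1}$ as an element of $\BZ^k\times[n]$. Write $\xi=\eta+3v$, where $v\in\BZ^{d_j}$ and the minimum of each coordinate on $\eta$ lies in $\{0,1,2\}$. The triple $(u,\eta,f)$ takes at most $n$ values, and it gives the component in $[n]$. For a coordinate $a$, let $m_a$ be the mark found above, or $0$ if there is none. The component in $\BZ^k$ consists of the integers
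\[
v_a-b\quad\text{and}\quad v_a-m_a/3-b\qquad(1\le a\le d_j,\ |b|\le2j).
\]
This encoding is injective.

Suppose that two points have codes in the same orthant of the same copy. Then each coordinate either agrees for the two points, or is at least $6j$ away from $0$ and from $m_a$ for both. So a translation identifies their balls of radius $j$ in $Y_j$, preserving types. Hence $g_i$ changes both codes in the same way.

There is therefore a rule $\rho_i$ that agrees with $g_i$ on $\mathcal O_{r_j}$. Since $g_i^2=1$, the map $\hat\rho_i$ agrees with $g_i$ on $\mathcal O_{r_j-1}$. Thus $w(g_1,\dots,g_j)$ fixes $y_0$.
\end{proof}

\begin{cor}\label{cor:amenable}
The group $G_\Omega$ is amenable.
\end{cor}

\begin{proof}
Being simple, $G_\Omega$ is generated by involutions. Any finitely many involutions, padded with copies of the identity, satisfy the hypothesis of Lemma \ref{lem:model} for all large $j$. The image of the uniform measure on $D_j$ is then moved by each of them by at most $2/j$ in the $\ell^1$-norm. So they generate an amenable group by Reiter's criterion.
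\end{proof}

\section{Finiteness properties}\label{sec:fin}

We first show that the complexes $K_j(\bar P)$ are partial resolutions of growing length. We then combine this with a stability argument to prove type $FP_\infty$. Both steps use the following complex.

\begin{lem}\label{lem:chess}
Let $V_1,\dots,V_k$ and $W_1,\dots,W_k$ be non-empty local sets with $\mu(W_i)>2\sum_a\mu(V_a)$. Consider the simplicial complex whose vertices are the pairs $(i,g)$, with $g\colon V_i\to W_i$ a local injection, and whose simplices are the sets of vertices with distinct indices and disjoint images. Its reduced homology vanishes in degrees at most $k-2$.
\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Assume that $V_1$ has the least measure, and fix a vertex $(1,g_1)$ with image $A$. Call $(i,g)$ \emph{bad} if $i\ne1$ and the image of $g$ meets $A$. Filter the augmented chain complex by the number of bad vertices.

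A simplex $\sigma$ of $q\ge1$ bad vertices contributes the augmented complex, shifted by $q$, for the remaining $k-q$ indices. Here the images of $\sigma$ are removed from each $W_i$, and $A$ is also removed if $i\neq1$. The measure removed is at most twice that of the images of $\sigma$, so the induction hypothesis applies.

The subcomplex without bad vertices contains the star of $(1,g_1)$, which is acyclic. The quotient is a sum over the other vertices $(1,g)$. Each summand is the augmented complex, shifted by $1$, for the indices $2,\dots,k$ and the sets $W_i-(A\cup gV_1)$. The induction hypothesis applies again.
\end{proof}

Let $V=\bigsqcup_{a\in S}V_a$ be a finite local partition. For $J\subset S$ put $P_J=P(\bigcup_{a\in J}V_a)$, with $P_\emptyset=\BZ$. Let $\tilde P_J\subset P_J$ consist of the elements whose restrictions to all proper subsets of $J$ vanish. Let $\mathcal F^kP(V)$ consist of the elements whose restrictions to all $J$ with $|J|<k$ vanish. Note that $\mathcal F^1P(V)=\bar P(V)$.

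\begin{cor}\label{cor:filtration}
If $2\mu(V)<\mu(W)$, then restriction induces an isomorphism
\[
\mathcal F^kP(V)/\mathcal F^{k+1}P(V)\cong\bigoplus_{|J|=k}\tilde P_J.
\]
\end{cor}

\begin{proof}
Only surjectivity needs proof. Apply Lemma \ref{lem:chess} to the sets $V_a$ with $a\in J$. The top chain group is $P_J$. Up to signs, the cycles one degree lower are the compatible families of elements of the $P_{J'}$ with $J'\subsetneq J$. So every such family extends to $P_J$. Given elements of $\tilde P_J$ for $|J|=k$, we extend them successively to all larger subsets of $S$.
\end{proof}

\begin{prop}\label{prop:iso}
If $2\mu(E_j)<\mu(W)$, then $\psi_j\colon K_j(\bar P)\to K_{j+1}(\bar P)$ induces an isomorphism on homology in degrees at most $j-2$.
\end{prop}

\begin{proof}
If a set $H$ of cells is a difference of two finite subcomplexes, we write $C_*(H)$ for the relative chain complex. It computes the Borel--Moore homology of the union of the open cells in $H$.

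For a non-empty set $J$ of marks, let $O_J=\{a\in\Delta_j\mid a_0\notin J\}$. Its Borel--Moore homology vanishes in degree $0$, because $\Delta_j$ is connected. The K\"unneth formula gives the following.
\begin{itemize}
\item[($\ast$)] The Borel--Moore homology of $(O_J)^j$ vanishes in degrees less than $j$.
\end{itemize}
We treat the three factors of $\psi_j$ in turn. All coefficient groups are free abelian.

\emph{The map $\phi$.} It restricts to a homology equivalence over every closed cell of $T_{j+1}$, and hence over every subcomplex. Filtering by the dimension of the carrier shows that it is a homology equivalence for any coefficient system.

\emph{The map $\beta$.} Since $Q_j$ is contractible, it suffices to show that the homology of the pair $(Q_j\times S_{j+1},\tilde T_j)$ with our coefficients vanishes in degrees less than $j$. Filter by the dimension of $s\in S_{j+1}$. Vertices contribute nothing.

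A simplex $s$ of dimension $q>0$ contributes, with a shift by $q$, the Borel--Moore homology of a union of $q+1$ open subsets of $Q_j$. These are the sets on which a given vertex of $s$ is not read. All their intersections have the form $(O_J)^j\times(\Delta_j)^j$. By ($\ast$) and the Mayer--Vietoris sequence, the homology of the union vanishes in degrees less than $j-q$, as required.

\emph{The map $\alpha$.} Partition each $E_\theta$ by fine types. By Corollary \ref{cor:filtration}, the map $\alpha$ is surjective with kernel $\bigoplus_\theta\mathcal F^2P(E_\theta)$. We show that the kernel has no homology in degrees at most $j-2$.

Filter it by $\dim f$, which is determined by the type of $\xi\times f$. The differential of the associated graded complex only replaces $\xi$ by its facets. This takes the cells of one fine type bijectively to those of another, so the $\mathcal F^k$ are subcomplexes. It is enough to treat $\mathcal F^k/\mathcal F^{k+1}$ for $k\ge2$.

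By Corollary \ref{cor:filtration}, this quotient is a sum of groups $\tilde P$ indexed by \emph{clusters}, by which we mean sets of $k$ fine types that have a common type. By T1, a cluster has the form
\[
\{(\xi+v_1,\omega_1),\dots,(\xi+v_k,\omega_k)\}\qquad\text{with }v_1=0.
\]
The differential replaces $\xi$ by a facet if the result is again a cluster, and omits that term otherwise. So the quotient is a direct sum of complexes $C_*(H)\otimes\tilde P$. In each summand the $v_a$ and $\omega_a$ are fixed, and $H$ is the set of all $\xi$ that give a cluster. By Lemma \ref{lem:labelled}, $H$ is closed under passing to cofaces inside the subcomplex of those $\xi$ for which $(\xi,\omega_1)$ is a fine type. So it is a difference of subcomplexes.

Suppose first that some $v_a$ is non-zero. Its entries in each factor add up to zero, so it has a non-zero entry that is not a head. Filter $H$ by the dimension of the cube $\prod_ih_i(\xi)$. Whether a simplex is read, the data T2 and T3, and the vanishing of the heads all depend only on this cube. So the part of $H$ over an open cube is either empty or cut out by the following conditions on the coordinates $x_b$ that are not heads:
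\[
x_b\ge0\ \text{ if }(v_a)_b=0\text{ for all }a,\qquad\quad x_b>\max_a\big(-(v_a)_b\big)\ \text{ otherwise.}
\]
If it is non-empty, it is homeomorphic to the product of the open cube with $2j$ simplices from which some facets have been removed. At least one of them is a $(j-1)$-simplex with at least one facet removed. The Borel--Moore homology of that factor is zero unless all its facets are removed, and then it is concentrated in degree $j-1$. So $C_*(H)$ has no homology in degrees at most $j-2$.

Suppose now that all $v_a$ vanish, so that the $\omega_a$ are distinct. Write $\xi=\xi'\times\xi''$, separating the factors of the readers from those of the testers, and filter $H$ by $\dim\xi'$. For fixed $\xi'$, the corresponding part of $H$ is either empty or equal to $\xi'\times(O_J)^j$. Here $J$ is the set of marks at which the reports T3 of the $k$ members differ. At a mark with symbol $\omega_1$, the first member reports the least name and the second does not. So $J\neq\emptyset$, and ($\ast$) finishes the proof.
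\end{proof}

\begin{cor}\label{cor:partial}
Given $n$ and $W$, the following holds for all large $j$. We have $H_i(K_j(\bar P))=0$ for $1\le i\le n$, and the augmentation $K_j(P)\to C(W)$ embeds $H_0(K_j(\bar P))$ in $C(W)$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:iso} we may replace $j$ by $\infty$. Now apply Lemmas \ref{lem:border}, \ref{lem:resolution} and \ref{lem:homology} to the exact sequence $0\to K_\infty(\bar P)\to K_\infty(P)\to K_\infty(\BZ)\to0$.
\end{proof}

Call a directed system of modules \emph{null} if its direct limit is zero. For a null system $M$, we write $\bH^i(G;M)$ and $\bExt^i(-,M)$ for the direct limits of the cohomology and Ext groups. We will use the criterion of Bieri--Eckmann and Brown.

\begin{thm}[{\cite[1.3]{Bi}, \cite{Br1}}]\label{thm:criterion}
A module $A$ is of type $FP_n$ if and only if $\bExt^i(A,M)=0$ for all $i\le n$ and all null systems $M$.
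\end{thm}

In the next two lemmas we assume that $n\ge1$ and that all groups $G_U$ are of type $FP_n$. For a chain complex, Ext means hyper-Ext.

\begin{lem}\label{lem:ext}
Let $M$ be a null system of $G_W$-modules, and let $K$ be a chain complex of $G_W$-modules in non-negative degrees.
\begin{enumerate}
\item[(a)] The functor $\bH^{n+1}(G_W;-)$ is left exact on null systems.
\item[(b)] If $H_i(K)=0$ for $1\le i\le n$, then $\bExt^{n+1}(H_0(K),M)\to\bExt^{n+1}(K,M)$ is injective.
\item[(c)] If every term of $K$ is a finite sum of modules $P(V)$ with $3\mu(V)<\mu(W)$, then restriction to the term of degree $0$ is injective on $\bExt^{n+1}(K,M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because $\bH^n(G_W;-)$ vanishes on null systems. Part (b) holds because the kernel of $K\to H_0(K)$ has no homology in degrees at most $n$.

By Lemma \ref{lem:gen}(a), each $P(V)$ in (c) is isomorphic to $\BZ[G_W/G_{W-V'}]$ for a copy $V'\subset W$ of $V$. So it is of type $FP_n$. The term of $K$ in degree $i\ge1$ thus has vanishing $\bExt^{n+1-i}$, and the hyper-Ext spectral sequence gives (c).
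\end{proof}

\begin{lem}\label{lem:stability}
For non-empty local sets $U\subset W$ and a null system $M$, the restriction $\bH^{n+1}(G_W;M)\to\bH^{n+1}(G_U;M)$ is injective.
\end{lem}

\begin{proof}
By removing small sets one at a time, we may assume that $V=W-U$ is non-empty and $3(n+2)\mu(V)<\mu(W)$. Let $K$ be the chain complex of the simplicial complex in Lemma \ref{lem:chess}, for $n+2$ copies of $V$ and $W$. Then $H_0(K)=\BZ$, and Lemma \ref{lem:ext}(b) and (c) apply. The term of degree $0$ is a sum of copies of $\BZ[G_W/G_U]$, so Shapiro's lemma gives the claim.
\end{proof}

\begin{thm}\label{thm:FP}
Every group $G_X$, for $X$ a non-empty local set, is of type $FP_\infty$.
\end{thm}

\begin{proof}
All these groups are of type $FP_1$ by Proposition \ref{prop:simple}. Assume that they are all of type $FP_n$. Let $M$ be a null system of $G_X$-modules and let $c\in\bH^{n+1}(G_X;M)$. By Theorem \ref{thm:criterion} we have to show that $c=0$. We do so by showing that its restriction to some $G_U$ comes from trivial coefficients.

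Write $X=W\sqcup B$ with $W$ and $B$ local and non-empty. For a local set $V\subset W$, let $M^V$ denote the invariants of $G_{V\cup B}$ in $M$. Then
\[
N=\big(C(W)\otimes M\big)\Big/\sum_{V\subset W}1_V\otimes M^V
\]
is a null system of $G_W$-modules. Tensoring $c$ with $C(W)$ gives a class $\hat c\in\bExt^{n+1}_{G_W}(C(W),N)$.

Suppose that $\varphi\in C(W)$ is fixed by a subgroup $\Gamma\le G_W$. The pullback of $\hat c$ along the $\Gamma$-map $\varphi\colon\BZ\to C(W)$ is then the image of $c|_\Gamma$ under
\[
\iota_\varphi\colon M\to N,\qquad m\mapsto\varphi\otimes m.
\]

Let $V\subsetneq W$ be local. The group $G_{V\cup B}$ has finitely many generators $s_1,\dots,s_k$, and they commute with $G_{W-V}$. So
\[
0\longrightarrow M^V\longrightarrow M\xrightarrow{\ (s_i-1)_i\ }M^{\oplus k}
\]
is an exact sequence of $G_{W-V}$-modules. Each $s_i$ fixes $c|_{G_{W-V}}$, because $c$ is defined on $G_X$. By Lemma \ref{lem:ext}(a), this restriction comes from $M^V$. It is therefore killed by $\iota_{1_V}$.

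Choose $j$ as in Corollary \ref{cor:partial}, with $3\mu(E_j)<\mu(W)$. The augmentation $K_j(P)\to C(W)$ sends an injection with image $V$ to $1_V$. By the previous paragraph and Shapiro's lemma, $\hat c$ pulls back to zero on the degree $0$ term of $K_j(P)$. By Lemma \ref{lem:ext}(c) it pulls back to zero on $K_j(P)$, and hence on $K_j(\bar P)$. By Lemma \ref{lem:ext}(b), it vanishes on the submodule $H_0(K_j(\bar P))\subset C(W)$.

Take a vertex type $\theta$ of $Y_j$ and two local injections $E_\theta\to W$ with disjoint images $U$ and $U'$. Then $\varphi=1_U-1_{U'}$ lies in this submodule and is fixed by $G_U$. Hence $\iota_\varphi$ kills $c|_{G_U}$. By Lemma \ref{lem:ext}(a), the class $c|_{G_U}$ comes from $\ker\iota_\varphi$.

Let $m\in\ker\iota_\varphi$, so that $\varphi\otimes m=\sum_i1_{V_i}\otimes m_i$ with $m_i\in M^{V_i}$. Partition $U$ into local sets $A$ with $3\mu(A)<\mu(B)$, such that each $A$ is contained in or disjoint from every $V_i$. Evaluating on $A$ gives $m=\sum_{V_i\supset A}m_i$. So $m$ is fixed by every $G_{A\cup B}$. By Lemma \ref{lem:gen}(b) it is fixed by $G_{U\cup B}$.

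Thus $G_U$ acts trivially on $\ker\iota_\varphi$. As $G_U$ is acyclic, we get $c|_{G_U}=0$. Lemma \ref{lem:stability} now gives $c=0$.
\end{proof}

Proposition \ref{prop:simple}, Corollary \ref{cor:amenable} and Theorem \ref{thm:FP} prove Theorem A for the group $G_\Omega$.

\begin{proof}[Proof of Theorem B]
It remains to show that $G_\Omega$ is not finitely presented and to count the isomorphism classes.

Suppose that $G_\Omega$ has a finite presentation. Replace $Y_j$ by a component of $Y_j^\emptyset$, which is a copy of $Q_j$, and carry out the construction at the levels below $j$. This gives a finite labelled complex. By Lemmas \ref{lem:levels} and \ref{lem:erase}, all its balls of radius $j$ occur in $Y_2$. For large $j$, the local descriptions of the generators therefore define an action of $G_\Omega$ on its cells. The action is non-trivial, because a point of $\Omega$ moved by a generator lies over $o_j$ for large $j$, where no marks are visible. This is impossible for an infinite simple group.

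There are infinitely many choices for each $\ell_j$, so there are $2^{\aleph_0}$ admissible sequences. By the proof of Lemma \ref{lem:levels}(b), the patterns of $Y_j$ determine $\ell_j$ and the patterns of $Y_{j+1}$. So the sequence is determined by $\mathcal G$ together with finitely many bisections and a finite clopen partition. A given groupoid thus arises from only countably many sequences. Finally, minimal groupoids of germs on Cantor sets with isomorphic topological full groups are isomorphic (\cite{M2}, \cite[Section 3.3]{N}). Hence there are $2^{\aleph_0}$ isomorphism classes among the groups $G_\Omega$.
\end{proof}

\end{document}
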